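\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb R}
\newcommand{\grad}{\nabla}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\Rr}{\mathcal R}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Classification of large mass global solutions for the planar parabolic-elliptic Patlak-Keller-Segel model with degradation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We determine the long-time behavior of all global solutions of the parabolic-elliptic Patlak-Keller-Segel model in $\Real^2$ with degradation of the chemical. The data are bounded with finite second moment, and there is no restriction on the mass $M$ or on symmetry. A global solution either converges to the heat kernel or blows up in infinite time at exactly one point. In the second case it splits into a stationary bubble of mass $8\pi$ and a heat kernel of mass $M-8\pi>0$, and outside a set of times of density zero its maximum grows linearly, with an explicit slope. Such solutions exist for every $M>8\pi$, and they form the threshold between spreading and finite time blow-up. This is unlike the model without degradation, where infinite time blow-up requires $M=8\pi$. The proof couples entropy methods with a logarithmically weighted virial identity, which controls the distribution of mass on all small scales at once.

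\bigskip

\section{Introduction}
This paper concerns the parabolic-elliptic Patlak-Keller-Segel (PKS) model of chemotaxis with degradation rate $\alpha>0$:
\begin{equation}\label{def:PKS}
\left\{
\begin{array}{l}
u_t+\grad\cdot(u\grad c)=\Delta u,\quad x\in\Real^2,\\
-\Delta c+\alpha c=u,\\
u(0)=u_0\in\X:=\set{u_0\in L^1(\Real^2;(1+\abs{x}^2)dx)\cap L^\infty:\ u_0\geq0,\ u_0\not\equiv0}.
\end{array}
\right.
\end{equation}
We write $M=\norm{u(t)}_1$ for the conserved mass, and
\[
G_t(x)=\frac1{4\pi t}e^{-\abs{x}^2/4t},\qquad U_{\lambda,z}(x)=\frac{8\lambda^2}{(\lambda^2+\abs{x-z}^2)^2}
\]
for the heat kernel and the \emph{bubbles}. The bubbles have mass $8\pi$ and are the stationary solutions when $\alpha=0$.

For $\alpha=0$ the mass decides the fate of the solution. It spreads self-similarly if $M<8\pi$ and blows up in finite time if $M>8\pi$ \cite{BDP,Wei}. If $M=8\pi$ it concentrates in infinite time \cite{BCM}, at a scale of order $(\log t)^{-1/2}$. This rate was obtained for special solutions in \cite{GM,DPDMW} and recently for all solutions by Buseghin and Collot \cite{BC}.

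For $\alpha>0$ the attraction is screened at long range, and the mass no longer decides. Concentrated data with $M>8\pi$ still blow up in finite time \cite{KS,BCKZ}. However, Bedrossian \cite{Bed} proved that data of any mass give global solutions converging to the heat kernel, provided they are sufficiently spread out (see also \cite{BCKZ}). These results describe two extreme regimes and leave open what lies between them. Convergence to the heat kernel without any smallness condition is known for bounded interaction kernels, which cannot produce concentration \cite{CGYZ,KaSo}, and for solutions of the fully parabolic model that are assumed to be bounded \cite{NSU}. In bounded domains, Suzuki \cite{Suz} showed that infinite time blow-up produces point masses of quantized size along sequences of times. To our knowledge it was not known, even for radial data, whether \eqref{def:PKS} has any global solution that does not spread.

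We show here that such solutions exist for every $M>8\pi$, and that all of them behave in the same way.

We use the standard local theory (see e.g. \cite{KS,BCKZ,BRB,BDP}). Each $u_0\in\X$ has a unique solution on a maximal interval $[0,T)$. It is smooth and positive for $t>0$, has finite second moment, and satisfies the free energy identity recalled in \S\ref{sec:static}. It is bounded on compact subintervals of $[0,T)$, and is unbounded if $T<\infty$. We give $\X$ the topology of $L^1\cap L^2$, in which the solution depends continuously on $u_0$ on compact subintervals of $[0,T)$. Euler's constant is denoted by $\gamma$.

\begin{theorem}[Classification]\label{thm:class}
Let $\alpha>0$ and $u_0\in\X$. Then exactly one of the following holds.
\begin{itemize}
\item[\textbf{(B)}] \emph{Finite time blow-up:} $T<\infty$.
\item[\textbf{(S)}] \emph{Spreading:} $T=\infty$, $\norm{u(t)}_\infty\lesssim(1+t)^{-1}$ and $\norm{u(t)-MG_t}_1\to0$.
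\item[\textbf{(C)}] \emph{Concentration in infinite time:} $T=\infty$ and $M>8\pi$. Let $z(t)$ be any maximum point of $u(t)$ and define $\lambda(t)$ by $\norm{u(t)}_\infty=8\lambda(t)^{-2}$. Then, as $t\to\infty$, $\lambda(t)\to0$, $z(t)$ converges to a point $z_\infty\in\Real^2$, and
\begin{align}\label{eq:resolution}
\norm{u(t)-U_{\lambda(t),z(t)}-(M-8\pi)G_t}_1\to0.
\end{align}
Moreover, there are $\beta>0$ and a set of times $E$ with $\abs{E\cap[0,t]}\lesssim t^{1-\beta}$ such that
\begin{align}\label{eq:rate}
\lim_{t\to\infty,\ t\notin E}\frac{\norm{u(t)}_\infty}{t}=\frac{16\pi e^{4\gamma}\alpha^2}{M-8\pi}.
\end{align}
\end{itemize}
\end{theorem}

The second theorem locates the solutions of type (C). In particular, it shows that they appear along each of the families of dilations considered in \cite{Bed}.

\begin{theorem}[Threshold solutions]\label{thm:threshold}
The data of type (B) and the data of type (S) form open subsets of $\X$. Hence every connected subset of $\X$ that meets both of them contains data of type (C). If $u_0\in\X$ has mass $M\leq8\pi$, then it is of type (S). If $M>8\pi$, then $L^{-2}u_0(\cdot/L)$ is of type (B) for small $L$, of type (S) for large $L$, and of type (C) for some $L$.
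\end{theorem}

\begin{remark}
The constant in \eqref{eq:rate} expresses an equilibrium between the two components of \eqref{eq:resolution}. The function $ue^{-c}$ is nearly constant for $\abs{x}\ll\sqrt t$. It equals $(M-8\pi)/4\pi t$ in the Gaussian and $e^{4\gamma}\alpha^2\lambda^2/2$ in the bubble, to leading order. The resulting scale $\lambda\approx t^{-1/2}$ is much smaller than in the case $\alpha=0$, and its leading term depends on the data only through $M$.
\end{remark}

\begin{remark}
There is never more than one bubble, however large $M$ is. The attraction between distant bubbles is exponentially weak, so several of them could survive by separating at a logarithmic rate. We show that the surrounding density moves each of them by only $o(\log t)$.
\end{remark}

\begin{remark}
The decomposition \eqref{eq:resolution} holds for all $t\to\infty$. We expect that $E$ can be taken empty in \eqref{eq:rate} and that the data of type (C) form a hypersurface, but we prove neither statement.
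\end{remark}

\section{Free energy and bubbles}\label{sec:static}
Replacing $u$ by $\alpha^{-1}u(t/\alpha,x/\sqrt\alpha)$, we may assume $\alpha=1$. Then $c=\K\ast u$, where $\K>0$ is the Bessel kernel:
\[
\grad\K(x)=-\frac{\kappa(\abs{x})}{2\pi}\frac{x}{\abs{x}^2},\qquad \kappa(r)=\int_0^\infty e^{-\sqrt{r^2+s^2}}ds .
\]
The function $\kappa$ is decreasing, and
\[
e^{-r}\leq\kappa(r)\leq\min(1,2e^{-r/2}),\qquad 1-\kappa(r)\lesssim r^2\log(2+1/r),\qquad \abs{r\kappa'(r)}\lesssim1 .
\]
We will also use that $\norm{\K}_2^2=1/4\pi$, that $\K$, $\grad\K$ and $\grad^2\K$ are $O(e^{-\abs{x}/2})$ away from the origin, and that
\begin{align}\label{eq:Kexp}
8\pi\K(x)=4\log(2/\abs{x})-4\gamma+O(\abs{x})\quad\text{as }x\to0.
\end{align}

Put $v=\grad c-\grad\log u$, so that $u_t+\grad\cdot(uv)=0$. Define
\[
F=\int u\log u-\frac12\int uc,\quad D=\int u\abs{v}^2,\quad M_2=\int\abs{x}^2u,\quad V=\frac1{8\pi}\iint\kappa(\abs{x-y})u(x)u(y).
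\]
The free energy identity is $F'=-D$. For a Lipschitz vector field $X$, symmetrization gives the virial identity
\begin{align}\label{eq:virial}
\int uv\cdot X=\int u\grad\cdot X-\frac1{4\pi}\iint\kappa(\abs{x-y})\frac{(x-y)\cdot(X(x)-X(y))}{\abs{x-y}^2}u(x)u(y).
\end{align}
Since $\frac d{dt}\int\varphi u=\int uv\cdot\grad\varphi$, we have $M_2'=4(M-V)$ and, for $s<t$,
\begin{align}
\abs{\int\varphi\,(u(t)-u(s))}&\lesssim\norm{\grad^2\varphi}_\infty(t-s),\label{ineq:C2}\\
\abs{\int\varphi\,(u(t)-u(s))}&\leq\norm{\grad\varphi}_\infty\left(M(t-s)\int_s^tD\right)^{1/2}.\label{ineq:C1}
\end{align}
We will often work with $f=(ue^{-c})^{1/2}$. It satisfies $2\grad f=-fv$ and $f^2\leq u$, so by Ladyzhenskaya's inequality
\begin{align}\label{ineq:f}
\norm{\grad f}_2^2\leq\int e^c\abs{\grad f}^2=D/4,\qquad\norm{f}_4^4\lesssim D.
\end{align}

For the rest of this section the time $t>0$ is fixed, $D<\infty$, and constants depend only on $M$. We write $u(A)=\int_Au$ and
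\[
m_x(r)=u(B(x,r)),\qquad \ell=\min(1,D^{-1/2}).
\]
The following estimate says that around any point the mass is close to either $0$ or $8\pi$ on all but boundedly many dyadic scales below $\ell$.

\begin{lemma}[Logarithmic virial estimate]\label{lem:log}
For all $x\in\Real^2$,
\[
\int_0^\ell m_x(r)\abs{8\pi-m_x(r)}\frac{dr}r\lesssim1.
\]
\end{lemma}
\begin{proof}
Translate so that the center is the origin, and write $m=m_0$. For $0<a<b\leq\ell$ set $w(r)=\int_a^b\mathbf 1_{r<s}\,ds/s$ and $X(x)=w(\abs{x})x$. Then $\abs{X}\leq b$ and $\grad\cdot X=2w+O(1)$. If $\abs{x}\leq\abs{y}$, then
\[
\abs{X(x)-X(y)-w(\abs{y})(x-y)}\leq\abs{x}\log\frac{\abs{y}}{\abs{x}}\leq\abs{x-y},
\]
and $(1-\kappa(\abs{x-y}))w(\abs{y})\leq2\abs{y}w(\abs{y})\lesssim1$. Therefore \eqref{eq:virial} reads
\begin{align*}
\int uv\cdot X&=2\int uw-\frac1{4\pi}\iint w(\max(\abs{x},\abs{y}))u(x)u(y)+O(1)\\
&=\frac1{4\pi}\int_a^bm(8\pi-m)\frac{dr}r+O(1).
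\end{align*}
The left side is at most $b\sqrt{MD}\leq\sqrt M$ in absolute value. Since $m$ is increasing, $8\pi-m$ changes sign at most once, and we apply this bound on each side of the change.
\end{proof}

Define the concentration scale $\rho(x)=\sup\set{r\leq\ell:m_x(r)\leq6\pi}$, which is positive and $1$-Lipschitz. Let $\Omega=\set{\rho<\ell}$ and $m_\ast=u(\Real^2\setminus\Omega)$. Choose points $x_1,x_2,\dots$ successively, with $\rho_j:=\rho(x_j)$. Here $x_j$ minimizes $\rho$ among the points $x\in\Omega$ for which $B(x,\rho(x))$ is disjoint from the earlier discs $B(x_i,\rho_i)$. Each disc carries mass $6\pi$, so the process stops after at most $M/6\pi$ steps. By considering the first disc that meets $B(x,\rho(x))$, we see that
\begin{align}\label{eq:cover}
\text{for each }x\in\Omega\text{ there is }j\text{ with }\rho_j\leq\rho(x)\text{ and }\abs{x-x_j}\leq2\rho(x).
\end{align}

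\begin{lemma}[Free energy bounds]\label{lem:energy}
We have
\begin{align}\label{ineq:Flow}
F\geq-m_\ast\log(1+M_2)-C\log(2+D).
\end{align}
If $D\leq1$, then also
\begin{align}\label{ineq:Fup}
e^c\approx\rho^{-4},\qquad F\leq m_\ast\log D+C.
\end{align}
\end{lemma}
\begin{proof}
We have $2\pi c(x)=\int_0^\infty\kappa(r)m_x(r)\,dr/r$. By Lemma \ref{lem:log}, both $\int_0^{\rho(x)}m_x\,dr/r$ and $\int_{\rho(x)}^\ell\abs{m_x-8\pi}dr/r$ are bounded. Hence $c=4\log(1/\rho)+O(\log(2+D))$. This gives the first claim in \eqref{ineq:Fup}, as well as
\[
F=\int u\log(u\rho^2)+O(\log(2+D)).
\]

Let $r_j=\abs{x-x_j}$ and $\omega_j=\min(\log_+(r_j/\rho_j),\log_+(\ell/r_j))$. Let $s_j\in[\rho_j,\ell]$ be the radius at which $m_{x_j}$ reaches $8\pi$, or $s_j=\ell$ if there is none. We bound $\omega_j$ by the first logarithm for $r_j<s_j$ and by the second for $r_j>s_j$. Then Fubini's theorem and Lemma \ref{lem:log} give
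\[
\int u\omega_j\leq\int_{\rho_j}^\ell\abs{m_{x_j}(r)-8\pi}\frac{dr}r\lesssim1.
\]
With $\omega=\sum_j\omega_j$, \eqref{eq:cover} implies
\[
\int_\Omega\rho^{-2}e^{-\omega}\lesssim\sum_j\int_{r_j\leq2\ell}\frac{\min(1,\rho_j/r_j)+r_j/\ell}{(\rho_j+r_j)^2}\,dx\lesssim1.
\]
Now use $u\log(u/h)\geq-h$, with $h=\rho^{-2}e^{-\omega}$ on $\Omega$ and $h=(1+M_2)^{-1}e^{-\abs{x}^2/(1+M_2)}$ off $\Omega$. This proves \eqref{ineq:Flow}.

If $D\leq1$, then $u\approx f^2\rho^{-4}$. By Sobolev's inequality and \eqref{ineq:f},
\[
\norm{\rho u}_2\lesssim\norm{\grad(f^2\rho^{-3})}_1\lesssim\int\rho^{-4}(f\abs{\grad f}+f^2)\lesssim1.
\]
On $\Omega$ we have $u\log(u\rho^2)\leq\rho^2u^2$. Off $\Omega$ we have $\rho=1$ and $u\log u\leq u\log D+Cf^4/D$. The upper bound on $F$ follows from \eqref{ineq:f}.
\end{proof}

For distinct points $y_1,\dots,y_k$, set $n_{ji}=(y_j-y_i)/\abs{y_j-y_i}$ and $e_j=\sum_{i\neq j}n_{ji}$. The map $x\mapsto x/\abs{x}$ is monotone, so
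\begin{align}\label{ineq:mono}
(e_j-e_i)\cdot n_{ji}\geq2\qquad(i\neq j).
\end{align}

\begin{lemma}[Bubble decomposition]\label{lem:dec}
There is $D_0=D_0(M)\in(0,1)$ such that the following holds if $D\leq D_0$. Let $\delta=D^{1/10}$, and let $x_1,\dots,x_k$ ($k\geq0$) be those of the chosen points for which $\rho_j<\delta$. Let $B_j=B(x_j,2\delta)$, and let $g$ be the restriction of $u$ to the complement of $\bigcup B_j$. Then:
\begin{itemize}
\item[(i)] $u(B_j)=8\pi+O(\delta)$, and $\abs{x_i-x_j}\geq\frac13\log(1/\delta)\geq10$ for $i\neq j$;
\item[(ii)] $\norm{g}_2+\norm{g-f^2}_1\lesssim\delta$;
\item[(iii)] $c=8\pi\sum_j\K(\cdot-x_j)+O(\delta)$ at distance at least $1/2$ from all the $x_j$;
\item[(iv)] $m_\ast=M-8\pi k+O(\delta)$ and $V=8\pi k+O(\delta^{1/6})$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:cover}, $\rho\geq\delta$ outside the $B_j$. Hence $\norm{g}_2\lesssim\delta^{-4}\norm{f}_4^2\lesssim\delta$. Outside the $B_j$ we have $0\leq g-f^2\leq gc$, where $\norm{c}_2\lesssim1$, and $\int_{B_j}f^2\lesssim D^{1/2}$. This proves (ii).

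For $i\neq j$ and $r\geq\abs{x_i-x_j}+\delta$ we have $m_{x_j}(r)\geq12\pi$. So Lemma \ref{lem:log} gives $\abs{x_i-x_j}\geq d_0$ for some $d_0=d_0(M)\in(0,1)$, if $D_0$ is small. We now use \eqref{eq:virial} for fields $X$ that are supported in $\bigcup B(x_j,d_0/2)$ and have bounded Lipschitz norm. The left side is $O(D^{1/2})$, and every term that involves $g$ is $O(\delta)$.

First take $X=x-x_j$ on $B(x_j,d_0/4)$, with support in $B(x_j,d_0/2)$. We obtain $2u(B_j)-u(B_j)^2/4\pi=O(\delta)$. Since $u(B_j)\geq6\pi$, this gives $u(B_j)=8\pi+O(\delta)$.

Next take $X=e_j$ on each $B(x_j,d_0/4)$, with $e_j$ as in \eqref{ineq:mono} for the points $x_j$. All contributions of $B_i\times B_j$ have the same sign. Hence $e^{-r}/r\lesssim\delta$ for $r=\abs{x_i-x_j}$, which completes (i).

Statement (iii) follows from (i) and $\norm{\K\ast g}_\infty\lesssim\delta$. The estimate on $V$ follows from (i), (ii) and $\kappa(r)\leq2e^{-r/2}$. Finally, by (ii), any disc of radius less than $1$ and mass $6\pi$ meets some $B_j$. Hence $\bigcup B_j\subset\Omega\subset\bigcup B(x_j,2)$, which gives the estimate on $m_\ast$.
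\end{proof}

\section{Global solutions}\label{sec:global}
We begin with three classical facts.

\begin{proposition}\label{prop:known}
\begin{itemize}
\item[(i)] (Pinsker and logarithmic Sobolev inequalities \cite{Gross}.) If $h\geq0$ has mass $m>0$, then
\[
\frac1{2m}\norm{h-mG_t}_1^2\leq\int h\log\frac h{mG_t}\leq t\int h\abs{\grad\log h+\frac x{2t}}^2.
\]
\item[(ii)] (Chen and Li \cite{CL}.) If $w>0$ is smooth and integrable on $\Real^2$ and $-\Delta\log w=w$, then $w$ is a bubble.
\item[(iii)] For $R\geq1$, the averages of a function $h$ over $B(y,1)$ and $B(y,R)$ differ by at most $C(\log2R)^{1/2}\norm{\grad h}_{L^2(B(y,R))}$.
\end{itemize}
\end{proposition}

Part (iii) follows by summing the Poincar\'e inequality over dyadic annuli. The next lemma is an $L^2$ form of the result of \cite{Bed}.

\begin{lemma}[Spreading]\label{lem:spread}
The solution is of type (S) if and only if $\norm{u(t_0)}_2^2<4\pi$ for some $t_0$.
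\end{lemma}
\begin{proof}
Necessity is clear. For sufficiency, $\norm{\grad c}_\infty\leq\norm{\K}_2\norm{\grad u}_2$ gives
\[
\frac d{dt}\norm{u}_2^2\leq-2\left(1-\norm{\K}_2\norm{u}_2\right)\norm{\grad u}_2^2.
\]
By Nash's inequality, $\norm{u(t)}_2^2\lesssim(1+t)^{-1}$. Since $\norm{u\grad c}_4\lesssim\norm{u}_\infty\norm{u}_2$, Duhamel's formula and Gr\"onwall's inequality give $T=\infty$. They also give
\[
\norm{u(t)}_\infty\lesssim t^{-1}+\int_{t/2}^t(t-s)^{-3/4}s^{-1/2}\norm{u(s)}_\infty ds,
\]
which implies the $L^\infty$ decay. Finally, $\norm{u\grad c}_1\lesssim\norm{u}_2^2$, so $\norm{u(t)-G_t\ast u_0}_1\lesssim t^{-1/2}\log t$ for large $t$.
\end{proof}

Local regularity criteria like the following one are well known \cite{SS,Suz,BC}. We include a short proof, which uses the Gaussian test function of Wei \cite{Wei}.

\begin{lemma}[Regularity below $8\pi$]\label{lem:reg}
Let $m_0<8\pi$, $r\leq1$ and $r^2<t_0<T$. If $\int_{B(x_0,r)}u(t)\leq m_0$ for all $t\in[t_0-r^2,t_0]$, then $u(t_0,x_0)\leq C(m_0,M)r^{-2}$.
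\end{lemma}
\begin{proof}
Suppose the estimate fails along a sequence of solutions and cylinders. In each cylinder, maximize $d^2u$, where $d=\min(r-\abs{x-x_0},(t-t_0+r^2)^{1/2})$. Rescale parabolically about the maximum point so that the value there is $1$. The rescaled solutions are at most $4$ on backward cylinders that exhaust $(-\infty,0]\times\Real^2$, and their degradation rates tend to $0$. The mass at distance greater than $R$ contributes $O(1/R)$ to the drift.

By interior parabolic estimates, a subsequence converges locally uniformly to a solution $w$ of the equation with $\kappa\equiv1$. It has mass at most $m_0$, and $w(0,0)=1$. For $s\leq0$ let $\tau=1-s$ and $\varphi=e^{-\abs{x}^2/4\tau}$. Then $\varphi_s+\Delta\varphi=-\varphi/\tau$ and
\[
(x-y)\cdot(x\varphi(x)-y\varphi(y))\leq\tfrac12\abs{x-y}^2(\varphi(x)+\varphi(y)).
\]
Thus \eqref{eq:virial} gives $\frac d{ds}\int\varphi w\leq-(1-m_0/8\pi)\tau^{-1}\int\varphi w$. Integrating from $s=-\infty$ yields $w(0,\cdot)=0$, a contradiction.
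\end{proof}

\begin{lemma}[No concentration at critical mass]\label{lem:crit}
If $M=8\pi$, there are no $t_n<T$ and $\xi_n\in\Real^2$ such that $u(t_n,\xi_n+\cdot)$ converges vaguely to a point mass $8\pi$ at the origin.
\end{lemma}
\begin{proof}
Fix $R\geq2$ with $\kappa(R-1)\leq1/6$. Let $\varphi$ be the bounded radial function with $\varphi(0)=0$ and $\varphi'(r)=\min(2r,(3R-r)_+)$. Then $\grad^2\varphi\leq2I$ and $\Delta\varphi\geq-1$, and $\Delta\varphi=4$ in $B(0,R)$. For fixed $\xi$, let $Q(t)=\int\varphi(x-\xi)u$, and let $h$ be the mass outside $B(\xi,R)$. Since $4M=M^2/2\pi$, \eqref{eq:virial} gives
\[
Q'\geq\int(\Delta\varphi(x-\xi)-4)u+\frac1{2\pi}\iint(1-\kappa(\abs{x-y}))u(x)u(y)\geq-5h+\frac{5h}{6\pi}m_\xi(1).
\]
If $Q\leq2\pi$, then $m_\xi(1)\geq6\pi$, and so $Q'\geq0$. Hence $Q(t)\geq\min(2\pi,Q(0))$, which is bounded below by a positive constant independent of $\xi$.
\end{proof}

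The proof of Theorem \ref{thm:class} has three parts. Steps 1--3 show that the number of bubbles is eventually constant and that the dissipation in similarity variables is integrable. The idea of playing the free energy against its own dissipation in Step 1 comes from Winkler \cite{Win}. Steps 4--7 leave a single bubble and prove \eqref{eq:resolution}. Steps 8--10 determine its scale and position.

\begin{proof}[\textbf{(Proof of Theorem \ref{thm:class})}]
The three cases are mutually exclusive. We assume that $T=\infty$ and that (S) fails, and we prove (C). Constants may now depend on $u_0$, all times are large, and $\beta\in(0,1)$ denotes a small exponent that may decrease from line to line.

\step{Step 1: Lower bound on the free energy.}
Since $M_2\lesssim1+t$, \eqref{ineq:Flow} shows that $Z=-F-M\log(2+t)$ satisfies $Z\leq C_1\log(2+D)$. Therefore $Z'\geq e^{Z/C_1}-2-M$. If $Z$ were ever large, it would become infinite in finite time. Hence $Z\lesssim1$, and $\int_1^tD\lesssim\log t$.

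\step{Step 2: The number of bubbles.}
Let $\epsilon=\min(1/2,\pi/M)$, and call $t$ \emph{good} if $D(t)\leq t^{-1+\epsilon}$. By Step 1, the times in $[t,2t]$ that are not good have measure $O(t^{1-\epsilon}\log t)$. Whenever $D(t)\leq D_0$, let $k(t)$ be the integer of Lemma \ref{lem:dec}. At good times Lemmas \ref{lem:energy} and \ref{lem:dec} give
\begin{align}\label{ineq:count}
-(M-8\pi k(t))\log t-C\leq F(t)\leq-(1-\epsilon)(M-8\pi k(t))\log t+C.
\end{align}
In particular, $\abs{F(t)/\log t+M-8\pi k(t)}\leq2\pi$. Since $F$ decreases, it follows that $k(s)\leq k(t)$ for good times $t\leq s\leq4t$. Every interval $[t,2t]$ contains good times, so $k(t)$ equals a constant $k$ at all large good times. If $k=0$, then $\norm{u(t)}_2\lesssim\delta$ and Lemma \ref{lem:spread} gives (S). So $k\geq1$. Put $M'=M-8\pi k$. Then $M'\geq0$, because $m_\ast\geq0$.

\step{Step 3: Relative entropy.}
Define
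\[
H=F+M'\log t+\frac{M_2}{4t},\qquad J=\int u\abs{v-\frac x{2t}}^2=D-\frac{2(M-V)}t+\frac{M_2}{4t^2}.
\]
Then $H'=-J+(V-8\pi k)/t$. The quantity $V$ is bounded, and it equals $8\pi k+O(t^{-\beta})$ at good times. Hence $\int_t^\infty\abs{V-8\pi k}ds/s\lesssim t^{-\beta}$. By \eqref{ineq:count}, $H$ is bounded below at good times. It follows that $J$ is integrable, that $H$ has a limit $H_\infty$, and that
\begin{align}\label{eq:H}
H(t)-H_\infty=\int_t^\infty J+O(t^{-\beta}).
\end{align}
Moreover,
\begin{align}\label{ineq:DJ}
D\leq2J+C/t,\qquad\text{so}\qquad\int_s^tD\to0\ \text{ if }t\to\infty\text{ and }s/t\to1.
\end{align}

\step{Step 4: Motion of the bubbles.}
By \eqref{ineq:C1} and \eqref{ineq:DJ}, the integral of a $1$-Lipschitz function against $u$ changes by $o(1)$ over any time interval of length $2$. Taking $D_0$ small, we get $k(s)=k(s')$ if $\abs{s-s'}\leq2$ and $D(s),D(s')\leq D_0$. Every $t$ is within distance $1/2$ of a time $s$ with $D(s)=o(1)$. Hence $k(s)=k$ for all large $s$ with $D(s)\leq D_0$.

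Fix a smooth radial cutoff $0\leq\chi\leq1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, and let $Y(x)=x\chi(x)$. For $t$ and $s$ as above, the map $\xi\mapsto\int Y(x-\xi)u(t)$ is $C^1$-close to $8\pi(x_j(s)-\xi)$ on $B(x_j(s),1/2)$. So the conditions
\[
\int Y(x-\xi)u(t,x)\,dx=0,\qquad m_\xi(1/4)>6\pi
\]
have exactly $k$ solutions. By the implicit function theorem these form $C^1$ curves $\xi_j(t)$. As $t\to\infty$, the distances $\abs{\xi_i-\xi_j}$ tend to infinity, and $u(t,\xi_j+\cdot)$ converges vaguely to a point mass $8\pi$ at the origin. For each $r>0$,
\begin{align}\label{eq:outsmall}
\sup\set{m_y(r):\abs{y-\xi_j}\geq2r\text{ for all }j}\to0.
\end{align}
Also $\abs{\xi_j}^2\lesssim M_2\lesssim t$. When $D\leq D_0$ we have $\xi_j=x_j+O(\delta)$, after relabeling.

Write $\chi_j=\chi(\cdot-\xi_j)$ and $\nu_j=\chi_ju$. Let $P_{ji}=\int\nu_j\grad\K\ast\nu_i=-P_{ij}$ be the force exerted by bubble $i$ on bubble $j$. We claim that
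\begin{align}\label{eq:motion}
(8\pi I+o(1))\,\xi_j'=\sum_{i\neq j}P_{ji}+O(\Rr),\qquad
\Rr=J\sqrt{\log t}+\sqrt{\frac{J\log t}t}+t^{-1-\beta}.
\end{align}
Differentiating the equation for $\xi_j$ gives
\begin{align}\label{eq:xi}
(8\pi I+o(1))\,\xi_j'=\int\chi_juv+\int(x-\xi_j)\grad\chi_j\cdot uv.
\end{align}
If $D>D_0$, then the right side and the $P_{ji}$ are $O(D)=O(J)$, and \eqref{eq:motion} holds.

Suppose that $D\leq D_0$, and put $\Lambda=D\log(1/D)$. By \eqref{ineq:f} and Proposition \ref{prop:known}(iii) with $R=D^{-1/2}$, we have $\norm{f}_{L^4(B(y,1))}^2\lesssim\Lambda$ for all $y$. Since $2\grad f=-fv$, we also have $\int_{B(y,1)}\abs{\grad f}^2\lesssim J+\Lambda(1+\abs{y}^2)t^{-2}$. Summing over unit discs,
\begin{align}\label{ineq:floc}
\norm{f^2e^{-\abs{x-\xi_j}/8}}_2\lesssim\Lambda,\qquad
\int\abs{\grad f^2}e^{-\abs{x-\xi_j}/4}\lesssim(\Lambda J)^{1/2}+\Lambda t^{-1/2}\lesssim\Rr.
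\end{align}
The last inequality uses $\Lambda\lesssim(J+1/t)\log t$. Since $uv=-e^c\grad f^2$ and $e^c\lesssim1$ on the support of $\grad\chi_j$, the last term of \eqref{eq:xi} is $O(\Rr)$.

For the other term, the oddness of $\grad\K$ gives
\[
\int\chi_juv=\sum_{i\neq j}P_{ji}+\int f^2e^c\grad\chi_j-\int f^2\Big(1-\sum_i\chi_i\Big)e^c\,\grad\K\ast\nu_j.
\]
Both integrals on the right live where $\abs{x-\xi_i}\geq1$ for all $i$. Let $c_j=8\pi\K(\cdot-\xi_j)$. By Lemma \ref{lem:dec}, in that region $e^{\abs{x-\xi_j}/4}(\grad\K\ast\nu_j-\grad c_j)$ is $O(\delta)$ in $L^2$. By the same lemma, on the support of $\grad\chi_j$ we have $e^c-e^{c_j}=O(\delta^{1/6})$, and everywhere
\[
\Big|\Big(1-\sum_i\chi_i\Big)e^c-(1-\chi_j)e^{c_j}\Big|\lesssim\delta+\sum_{i\neq j}e^{-\abs{x-\xi_i}/2}.
\]
Moreover, $e^{-\abs{x-\xi_i}/2}e^{-\abs{x-\xi_j}/2}\lesssim\delta^{1/12}e^{-\abs{x-\xi_j}/4}$ for $i\neq j$. Hence, up to an error $O(\delta^{1/12}\Lambda)=O(J+t^{-1-\beta})$, the two integrals add up to
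\[
\int f^2\left(e^{c_j}\grad\chi_j-(1-\chi_j)\grad e^{c_j}\right)=\int\left((1-\chi_j)e^{c_j}-1\right)\grad f^2.
\]
This is $O(\Rr)$ by \eqref{ineq:floc}, which proves \eqref{eq:motion}.

\step{Step 5: There is only one bubble.}
Since $J$ is integrable, the Cauchy-Schwarz inequality gives $\int^t\Rr=o(\log t)$. Take $n_{ji}$ and $e_j$ as in \eqref{ineq:mono} for the points $\xi_j$. Their distances diverge, so $P_{ji}=-p_{ij}(n_{ji}+o(1))$, where $p_{ij}=\int\nu_j(\abs{\grad\K}\ast\nu_i)=p_{ji}>0$. By \eqref{eq:motion} and \eqref{ineq:mono},
\[
\frac d{dt}\sum_{i<j}\abs{\xi_i-\xi_j}=\sum_je_j\cdot\xi_j'\leq-\frac{2-o(1)}{8\pi}\sum_{i<j}p_{ij}+C\Rr\leq C\Rr.
\]
Thus $\abs{\xi_i-\xi_j}=o(\log t)$. On the other hand, Lemma \ref{lem:dec}(i) gives $\abs{\xi_i-\xi_j}\gtrsim\log t$ at good times. Therefore $k=1$. Writing $\xi=\xi_1$, we have
\begin{align}\label{ineq:xi}
\abs{\xi'}\lesssim\Rr,\qquad\abs{\xi(t)}=o(\log t).
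\end{align}
Lemma \ref{lem:crit} excludes $M=8\pi$, so $M'=M-8\pi>0$.

\step{Step 6: The inner profile.}
Concentration at $\xi(t)$ forces $\lambda(t)\to0$. By \eqref{eq:outsmall}, \eqref{ineq:C1} and Lemma \ref{lem:reg}, for each $r>0$ the solution is uniformly bounded on $\set{\abs{x-\xi(t)}\geq r}$ for large $t$. Hence $z(t)-\xi(t)\to0$.

Let $t_n\to\infty$ and $w_n(s,y)=\lambda^2u(t_n+\lambda^2s,z+\lambda y)$, where $\lambda$ and $z$ are evaluated at $t_n$. We have $w_n(0,\cdot)\leq8$. By \eqref{ineq:C1} and \eqref{ineq:DJ}, the mass of $w_n(s)$ in any disc of radius $1/4$ is at most $3\pi$ for $-1\leq s\leq0$. So Lemma \ref{lem:reg} bounds $w_n$ on $[-1/2,0]\times\Real^2$. As in the proof of that lemma, along a subsequence $w_n$ and the rescaled drifts converge locally uniformly.

The rescaled flux $uv$ has space-time $L^1$ norm at most $(M\int_{t_n-\lambda^2}^{t_n}D)^{1/2}$, which tends to $0$. So the limit $w$ is independent of $s$ and satisfies $\grad w=wb$, where the limiting drift $b$ has divergence $-w$. Also $w(0)=8=\max w$. Hence $w>0$ and $-\Delta\log w=w$, and Proposition \ref{prop:known}(ii) gives $w=U_{1,0}$. We conclude that as $t\to\infty$, locally uniformly in $y$,
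\begin{align}\label{eq:inner}
\lambda^2u(t,z+\lambda y)\to U_{1,0}(y),\qquad c(t,z+\lambda y)-c(t,z)\to-2\log(1+\abs{y}^2).
\end{align}
Let $B=B(z(t),1)$. Since $u(B)\to8\pi$, it follows that $\norm{u-U_{\lambda,z}}_{L^1(B)}\to0$.

\step{Step 7: The outer profile.}
At times when $D\leq D_0$, the mass of $f^2$ is $m_f=M'+O(\delta)$. Since $\grad\log f^2=-v$ and $f^2\leq u$, Proposition \ref{prop:known}(i) gives
\begin{align}\label{ineq:LSI}
\norm{f^2-m_fG_t}_1^2\lesssim\int f^2\log\frac{f^2}{m_fG_t}\leq tJ.
\end{align}
As $J$ is integrable, we can choose $s=s(t)\leq t$ with $s/t\to1$ and $sJ(s)\to0$. Then $\norm{g(s)-M'G_s}_1\to0$.

To pass from $s$ to $t$, fix $\eta>0$ and let $\zeta(x)=1-\chi(x/\eta\sqrt t)$. For $\tau\in[s,t]$,
\[
(\partial_\tau-\Delta)(\zeta u)=-\grad\cdot(\zeta u\grad c+2u\grad\zeta)+u\Delta\zeta+u\grad c\cdot\grad\zeta.
\]
By \eqref{ineq:xi}, the bubble is at distance $\gtrsim\eta\sqrt t$ from the support of $\zeta$. On that support $\grad c$ is bounded, by Step 6. When $D\leq D_0$ we also have $\norm{u}_{L^2(B^c)}^2\lesssim\norm{f}_4^4\lesssim D$. Hence at all these times
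\[
\norm{u\grad c}_{L^1(\operatorname{supp}\zeta)}\lesssim_\eta\min(1,D)+1/t.
\]
Duhamel's formula and \eqref{ineq:DJ} now give
\[
\norm{\zeta u(t)-G_{t-s}\ast(\zeta u(s))}_1\lesssim_\eta\int_s^t(t-\tau)^{-1/2}\left(\min(1,D(\tau))+t^{-1/2}\right)d\tau\to0.
\]
Thus $\norm{\zeta(u(t)-M'G_t)}_1\to0$. Since $u(B^c)\to M'$ and $\eta$ is arbitrary, $\norm{u-M'G_t}_{L^1(B^c)}\to0$. Together with Step 6, this proves \eqref{eq:resolution}.

\step{Step 8: The scale of the bubble.}
Call $t$ \emph{calm} if $t\log t\,J(t)\leq c_0$, where $c_0>0$ is a small constant. There are arbitrarily large calm times, because $J$ is integrable. In this step and the next, $t\to\infty$ through calm times. Then $D\lesssim1/t$ and $\delta\lesssim t^{-1/10}$, and \eqref{ineq:xi} gives $\int_Bu\abs{v}^2=o(1/t)$.

The function $\phi=f/\sqrt{G_t}$ satisfies $\int G_t\abs{\grad\phi}^2\leq J/4$, and $G_t\approx1/t$ on $B(z,\sqrt t)$. By \eqref{ineq:LSI}, the average of $\phi$ over that disc tends to $\sqrt{M'}$. By Proposition \ref{prop:known}(iii), the average of $\phi$ over $B$ is therefore $\sqrt{M'}+o(1)+O((t\log t\,J)^{1/2})$.

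We have $\rho\gtrsim\lambda$, because $u\leq8\lambda^{-2}$. By \eqref{eq:inner} and $m_z(2)\to8\pi$, a disc centered in $B$ of radius less than $1$ and mass $6\pi$ must meet $B(z,C\lambda)$. Also $\rho(z)\lesssim\lambda$. Hence $\rho\approx\lambda+\abs{x-z}$ on $B$, and $e^c\approx(\lambda+\abs{x-z})^{-4}$ there by \eqref{ineq:Fup}. In particular, $\int_{B(z,r)}\abs{\grad f}^2=r^4o(1/t)$ uniformly for $\lambda\leq r\leq1$.

Let $\sqrt a$ be the average of $f$ over $B(z,\lambda)$. Summing the Poincar\'e inequality over dyadic discs gives $\int_{B(z,r)}\abs{f-\sqrt a}^2=r^6o(1/t)$ in the same range. Therefore
\begin{align}\label{eq:a}
\int_Be^c\abs{f-\sqrt a}^2=o(1/t),\qquad a=\frac{M'}{4\pi t}\left(1+o(1)+O\big((t\log t\,J)^{1/2}\big)\right).
\end{align}
We fix $c_0$ so small that $a\approx1/t$. By \eqref{eq:inner}, $f/f(z)\to1$ uniformly on $B(z,\lambda)$, so $ae^{c(z)}=(8+o(1))\lambda^{-2}$. Since $e^{c(z)}\approx\lambda^{-4}$, this gives $\lambda^2\approx1/t$. Then \eqref{eq:a} implies
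\begin{align}\label{ineq:tail}
\int_B\abs{u-ae^c}\lesssim t^{-1/2},\qquad u(B\setminus B(z,r))\lesssim\lambda^2/r^2\quad(\lambda\leq r\leq1).
\end{align}
Thus $m_z(r)=8\pi+O(\delta+\lambda^2/r^2)$ for $\lambda\leq r\leq1$. We also have $m_z(r)=8\pi+O(\delta r)$ for $r\geq1$ and $m_z(r)\lesssim r^2/\lambda^2$ for $r\leq\lambda$. By \eqref{eq:inner} and dominated convergence in $2\pi c(z)=\int\kappa m_z\,dr/r$,
\[
c(z)=(\K\ast U_{\lambda,0})(0)+o(1)=4\log(2/\lambda)-4\gamma+o(1).
\]
Here we used \eqref{eq:Kexp} and $\int U_{1,0}\log\abs{y}\,dy=0$. Combining this with $ae^{c(z)}=(8+o(1))\lambda^{-2}$, we find
\begin{align}\label{eq:lambda}
\lambda^2=(2e^{-4\gamma}+o(1))\,a,\qquad c(z)=s_0+o(1),\qquad s_0:=\log(4e^{4\gamma}/a^2).
\end{align}

\step{Step 9: The energy of the bubble.}
Let $F_\ast=4\pi\log(4e^{4\gamma})-8\pi$. We claim that
\begin{align}\label{ineq:Fstar}
F-\int f^2\log f^2-F_\ast\to0,\qquad F-\int f^2\log f^2-F_\ast\leq Ct^{-\beta}.
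\end{align}
Write $F=\int u\log f^2+\frac12\int uc$. Off $B$ we have $0\leq u-f^2\lesssim cf^2$, and $\int_{B^c}uc\lesssim\delta$. Moreover $f^2\abs{\log f^2}\lesssim f^{3/2}+f^{5/2}$, and $c$ is bounded in each $L^p$ with $p<\infty$. By \eqref{ineq:f}, the contribution of $B^c$ to $F$ is therefore $\int_{\Real^2}f^2\log f^2+O(t^{-\beta})$.

On $B$ we have $f^2/a\leq\norm{u}_\infty/a\lesssim t^2$, and hence
\[
u-ae^c\leq u\log(f^2/a)\leq C\log t\,\abs{u-ae^c}.
\]
By \eqref{ineq:tail}, $\int_Bu\log f^2=8\pi\log a+O(t^{-\beta})$. Since $8\pi\log a+4\pi(s_0-2)=F_\ast$, it remains to prove
\begin{align}\label{ineq:uc}
\int_Buc-8\pi(s_0-2)\to0,\qquad\int_Buc\leq8\pi(s_0-2)+Ct^{-\beta}.
\end{align}
On $B$ we have $\abs{c-c(z)}\lesssim\log(2+\abs{x-z}/\lambda)$. So the first claim follows from \eqref{eq:inner}, \eqref{ineq:tail}, \eqref{eq:lambda} and $\int U_{1,0}\log(1+\abs{y}^2)\,dy=8\pi$.

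For the second claim we use the classical isoperimetric argument for Liouville's equation (see \cite{Ban,CL}). First let $x\in B$ and $r=\abs{x-z}\geq\lambda$. In $\K\ast u$, split the integral over $B$ at $\abs{y-z}=r/2$, and use \eqref{ineq:tail} and $\norm{u}_\infty\lesssim t$. This gives
\begin{align}\label{eq:far}
c(x)=8\pi\K(x-z)+O\big((\lambda/r+\delta)\log t\big).
\end{align}
Let $r_1=\lambda t^{1/100}$ and $s_1=4\log(2/r_1)-4\gamma$. For $s\geq s_1$ the set $\set{c>s}$ lies in $B$. Put
\[
A(s)=\abs{\set{c>s}},\qquad n(s)=\eta+\int_{c>s}ae^c,
\]
where now $\eta=Ct^{-1/2}$ is the first bound in \eqref{ineq:tail}. Thus $u(\set{c>s})\leq n(s)$.

By \eqref{eq:far} and \eqref{eq:Kexp}, on the annulus $r_1(1+Ct^{-1/200})<r<t^{-1/4}$ we have $c\leq s_1$ and $e^c=16e^{-4\gamma}r^{-4}(1+O(t^{-1/200}))$. Also $\int_Bae^c=8\pi+O(\delta)$. Note that
\[
16\pi e^{-4\gamma}ar_1^{-2}=8\pi e^{(s_1-s_0)/2}\approx t^{-1/50},
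\]
which is much larger than $t^{1/200}(\delta+\sqrt\eta)$. Subtracting the contribution of the annulus, we obtain
\begin{align}\label{ineq:start}
8\pi(1-\sqrt\eta)-n(s_1)\geq8\pi e^{(s_1-s_2)/2},\qquad s_2:=s_0+Ct^{-1/200}.
\end{align}

For almost every $s$, we have $\int_{c=s}\abs{\grad c}=\int_{c>s}(u-c)\leq n(s)$. The isoperimetric inequality and the coarea formula then give $4\pi A\leq-nA'$, that is, $-nn'\geq4\pi ae^sA$. Integrating this from $s$ to $\infty$, we get
\[
\tfrac12n^2\geq4\pi\int_s^\infty ae^\sigma A(\sigma)\,d\sigma=4\pi(n-\eta-ae^sA).
\]
Combining the last two inequalities gives $-n'\geq4\pi-n/2-4\pi\eta/n$. So, as long as $n\geq\sqrt\eta$, the nondecreasing function $y=8\pi(1-\sqrt\eta)-n$ satisfies $y'\geq y/2$. With \eqref{ineq:start}, this yields
\[
u(\set{c>s})\leq\sqrt\eta+8\pi\big(1-e^{(s-s_2)/2}\big)_+\qquad(s\geq s_1).
\]
Since $\max c\lesssim\log t$, we conclude that
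\[
\int_Buc\leq s_1u(B)+\int_{s_1}^{\max c}u(\set{c>s})\,ds\leq8\pi(s_2-2)+Ct^{-\beta}.
\]
This proves \eqref{ineq:uc}, and hence \eqref{ineq:Fstar}.

\step{Step 10: Conclusion.}
At calm times, $1-e^{-c}\lesssim\delta+e^{-\abs{x-z}/2}$ by Lemma \ref{lem:dec}(iii). Hence $\int\abs{x}^2(u-f^2)\lesssim\delta t+1+\abs{z}^2$, and
\[
H=\left(F-\int f^2\log f^2\right)+M'\log\frac{M'}{4\pi}+\int f^2\log\frac{f^2}{m_fG_t}+O(t^{-\beta}).
\]
By \eqref{ineq:Fstar} and \eqref{ineq:LSI}, we get $H_\infty=F_\ast+M'\log(M'/4\pi)$, and $H-H_\infty\leq tJ+Ct^{-\beta}$ at calm times. Let $S(t)=\int_t^\infty J$. By \eqref{eq:H} and the definition of calm times, for almost every large $t$,
\[
-tS'=tJ\geq\min\left(S-Ct^{-\beta},\ c_0/\log t\right).
\]
There are arbitrarily large $t_0$ with $S(t_0)<c_0/\log t_0$, since otherwise $J$ would not be integrable. For such a $t_0$, let $\bar S(t)=c_0(t_0/t)^\beta/\log t_0$. For $t\geq t_0$ we have $\bar S\leq c_0/\log t$. Wherever $S\geq\bar S$, it follows that
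\[
-tS'\geq\bar S-Ct^{-\beta}\geq\beta\bar S=-t\bar S'.
\]
Hence $S\leq\bar S$, that is, $\int_t^\infty J\lesssim t^{-\beta}$.

It follows that $\Rr$ is integrable. By \eqref{ineq:xi}, $\xi(t)$ converges, and so does $z(t)$. Finally, let $E=\set{t:J(t)>t^{-1-\beta/2}}$. Then $\abs{E\cap[0,t]}\lesssim t^{1-\beta/2}$, and $t\log t\,J\to0$ outside $E$. By \eqref{eq:a} and \eqref{eq:lambda}, $t\lambda^2\to e^{-4\gamma}M'/2\pi$ outside $E$. This is \eqref{eq:rate} for $\alpha=1$, and the general case follows by scaling.
\end{proof}

\section{Threshold solutions}\label{sec:threshold}
The main point in Theorem \ref{thm:threshold} is that (B) is an open condition. The usual criteria do not give this, because they need a concentrated mass strictly larger than $8\pi$, while a singularity may carry exactly $8\pi$. We show that the singularity is always surrounded by a polynomially small amount of extra mass, and that this is enough to make nearby solutions collapse. We use the bump function of \cite{BCKZ}, together with a cancellation that comes from optimizing its center.

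\begin{lemma}[Mass near a singularity]\label{lem:atom}
If $T<\infty$, then $u(t)$ converges narrowly to a measure $\mu$ as $t\to T$. After a translation, $m_a:=\mu(\set{0})\geq8\pi$. Moreover, there is $p>0$ such that $\mu(\set{3r\leq\abs{x}\leq5r})\gtrsim r^p$ for all small $r$.
\end{lemma}
\begin{proof}
The first two statements go back to \cite{SS}. The limit exists by \eqref{ineq:C2} and the bound on $M_2$. If all atoms of $\mu$ were smaller than $8\pi$, there would be $r>0$ with $\sup_x\mu(B(x,2r))<8\pi$. Then \eqref{ineq:C2} and Lemma \ref{lem:reg} would bound $u$ up to time $T$, which is impossible.

For the last statement, let $L$ be a large constant and set
\[
R(t)^2=r^2+L^2(T-t),\qquad y(t)=(4R(t),0),\qquad h=\left(1-\abs{x-y}^2/R^2\right)_+,\qquad\varphi=h^4.
\]
By \eqref{ineq:C2}, the mass of $u(t)$ in $B(y,2R)$ is at most $\mu(\set{0<\abs{x}<7R})+CL^{-2}$. This is less than any prescribed $\epsilon>0$, provided that $L$ is large and $R\leq R_0$ with $R_0$ small.

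We have $R^2\Delta\varphi=48h^2-64h^3$ and $R^2\abs{\varphi_t}\lesssim L^2h^3$. For $x,x'\in B(y,2R)$,
\[
R^2\abs{\grad\varphi(x)-\grad\varphi(x')}\lesssim\left(h(x)^2+h(x')^2\right)\abs{x-x'}.
\]
All other pairs contribute $O(R^{-2}\int h^3u)$ to \eqref{eq:virial}. Hence, for $\epsilon$ small,
\[
R^2\frac d{dt}\int\varphi u\geq\int(47h^2-Ch^3)u\geq-C'\int\varphi u.
\]
Integrate from a fixed time $t_0>0$ with $0<L^2(T-t_0)\leq R_0^2/2$. Since $u(t_0)>0$, the integral $\int\varphi(t_0)u(t_0)$ is bounded below uniformly for small $r$. We obtain $\int\varphi(T)\,d\mu\gtrsim r^{2C'/L^2}$, and $\varphi(T)$ is supported in the stated annulus.
\end{proof}

\begin{proof}[\textbf{(Proof of Theorem \ref{thm:threshold})}]
The set of data of type (S) is open by Lemma \ref{lem:spread} and continuous dependence.

Let $u$ be of type (B), with $\mu$, $m_a$ and $p$ as in Lemma \ref{lem:atom}. Let $\epsilon>0$ be a small constant, and let $b>0$ be small depending on $\epsilon$ and $u$. Put
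\[
R=\sqrt b,\qquad\Phi_\xi(x)=\left(1-\abs{x-\xi}^2/b^2\right)_+^2.
\]
By Lemma \ref{lem:atom}, $\int\Phi_0\,d\mu\geq m_a+2c_1b^p$, with $c_1>0$ independent of $b$. Take $t_1<T$ close to $T$, and let $\tilde u$ be any solution whose data are close enough to $u_0$. Then $\int\Phi_0\tilde u(t_1)\geq m_a+c_1b^p$.

Suppose that $\tilde u$ exists on $[t_1,t_1+b^{3/2}]$. Since $b^{3/2}/R^2=\sqrt b$, \eqref{ineq:C2} shows that throughout this interval
\begin{align}\label{ineq:masses}
\tilde u(B(0,2R))\leq m_a+\epsilon,\qquad\tilde u\big(B(0,2R)\setminus B(0,R/4)\big)\leq\epsilon.
\end{align}
Consider the Lipschitz function $N(t)=\max_{\abs{\xi}\leq R/2}\int\Phi_\xi\tilde u(t)$. We claim that, at almost every time at which $N\geq m_a$,
\begin{align}\label{ineq:N}
b^2N'\geq7(N-m_a)-Cb^{p+1}.
\end{align}

Fix such a time and a maximizer $\xi$. By \eqref{ineq:masses} we have $\abs{\xi}<R/2$, so $\xi$ is a critical point. Let $w(y)=b^2\tilde u(\xi+by)$ and $\theta(y)=(1-\abs{y}^2)_+$, and define
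\[
m=\int_{\abs{y}<1}w,\qquad I=\int_{\abs{y}<1}\abs{y}^2w.
\]
Criticality means that $\int\theta yw=0$, and hence $|\int_{\abs{y}<1}yw|\leq I$. From \eqref{ineq:masses} and $N\geq m_a$ we get
\[
I\leq\epsilon,\qquad\int_{\abs{y}>1}\abs{y}^{-2}w\leq2\epsilon.
\]
Also $N\leq m-I$. By \eqref{eq:virial},
\[
b^2N'\geq-8m+16I+\frac1\pi\iint\kappa(b\abs{y-y'})\,q(y,y')\,w(y)w(y'),
\]
where
\[
q(y,y')=\frac{(y-y')\cdot(\theta(y)y-\theta(y')y')}{\abs{y-y'}^2}.
\]

If $\abs{y},\abs{y'}<1$, then $\abs{q}\leq2$ and
\[
q=1-\frac{\abs{y}^2+\abs{y'}^2}2-\frac{(\abs{y}^2-\abs{y'}^2)^2}{2\abs{y-y'}^2}\geq1-\abs{y}^2-\abs{y'}^2-y\cdot y'.
\]
For these pairs we also have $1-\kappa(b\abs{y-y'})\lesssim b\abs{y-y'}^2+b^{p+1}$, as one sees by comparing $\abs{y-y'}$ with $b^p$. So they contribute at least $m^2-2mI-I^2-C(bI+b^{p+1})$ to the double integral.

If $\abs{y}<1\leq\abs{y'}$, then $\kappa q=\theta(y)\,y\cdot W(y-y')$, where $W(x)=\kappa(b\abs{x})x/\abs{x}^2$. Since $\int\theta yw=0$, we may subtract $\theta(y)\,y\cdot W(-y')$. From $\abs{\grad W(x)}\lesssim\abs{x}^{-2}$ we get
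\[
\theta(y)\abs{y}\abs{W(y-y')-W(-y')}\lesssim\frac{(1-\abs{y})\abs{y}^2}{\abs{y'}(\abs{y'}-\abs{y})}\leq\frac{\abs{y}^2}{\abs{y'}^2}.
\]
So these pairs contribute $O(\epsilon I)$. On the remaining pairs $q=0$. Altogether,
\[
b^2N'\geq\frac{(m-2I)(m-8\pi)}\pi-C(\epsilon+b)I-Cb^{p+1}.
\]
Now $m-2I\geq7\pi$ and $m-8\pi\geq N-m_a+I$, which proves \eqref{ineq:N}.

Since $N(t_1)-m_a\geq c_1b^p$, \eqref{ineq:N} gives $N(t_1+b^{3/2})-m_a\geq\frac12c_1b^pe^{7/\sqrt b}$. For small $b$ this contradicts \eqref{ineq:masses}. Hence $\tilde u$ blows up before time $T+b^{3/2}$, and the set of data of type (B) is open.

By Theorem \ref{thm:class}, any data in neither of these two disjoint open sets are of type (C). This gives the statement about connected sets. If $M\leq8\pi$, then Lemmas \ref{lem:atom} and \ref{lem:crit} exclude (B), and Theorem \ref{thm:class} gives (S).

Finally, let $M>8\pi$. The curve $L\mapsto L^{-2}u_0(\cdot/L)$ is continuous in $\X$. For large $L$ these data are of type (S), by Lemma \ref{lem:spread}. For small $L$ we argue as in \cite{KS}. Since $1-\kappa(r)\leq r$,
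\[
M_2'\leq4M\left(1-\frac M{8\pi}\right)+CM^{3/2}M_2^{1/2}.
\]
If $M_2(0)$ is small, a global solution would therefore have negative second moment after a finite time. So the data are of type (B) for small $L$, and the curve contains data of type (C).
\end{proof}

\end{document}
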